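\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fB}{\mathfrak B}
\newcommand{\bE}{\mathbf E}
\newcommand{\al}{\alpha}\newcommand{\be}{\beta}\newcommand{\ga}{\gamma}
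\newcommand{\de}{\delta}\newcommand{\ep}{\varepsilon}\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}\newcommand{\La}{\Lambda}\newcommand{\Ga}{\Gamma}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\Pin}{Pin}

\title{Koszul duality and nonlinear real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\tilde G$ be the nonlinear double cover of a real form of a simple, simply connected complex group. To each block of genuine Harish-Chandra modules for $\tilde G$ we attach a block of twisted equivariant sheaves on the flag variety of a dual group. Our first main result is that the two blocks are Koszul dual: the Harish-Chandra modules are the nilpotent modules over the extension algebra of the simple sheaves. Our second main result is that standard modules correspond to stalks. Vogan's character duality follows for every such $\tilde G$ and every infinitesimal character. Both results rest on our third main result, a rigidity theorem for module categories over Soergel bimodules.
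\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this paper, we prove Vogan's character duality, and the Koszul duality that categorifies it, for the nonlinear double covers of simple real groups.

The multiplicities of irreducible modules in standard modules are the combinatorial input to current work on the unitary dual. For linear groups, Davis and Vilonen \cite{DV1} showed that the Lusztig--Vogan polynomials, which record these multiplicities, also determine the Hodge numbers and the signs of the Jantzen forms. They suggested that this should bear on Koszul duality for real groups. Their later unitarity criterion \cite{DV2} holds for nonlinear groups as well, where, as they point out, the combinatorics is less well understood.

For a linear group, the multiplicities are governed by Vogan duality \cite{ic4, ABV}: they are the stalk multiplicities of intersection complexes on a flag variety of the dual group. Soergel \cite{So01} conjectured that the extension algebra of these complexes describes the category of representations itself. Bezrukavnikov and Vilonen \cite{BV} proved this for quasi-split groups, at regular integral infinitesimal character and when the dual block is principal. Ionov and Yun \cite{IY} gave a second proof.

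For nonlinear groups, character duality has been established family by family, by comparing Kazhdan--Lusztig algorithms. Renard and Trapa \cite{RT00} treated the metaplectic group, Adams and Trapa \cite{AT} the simply laced groups, and Crofts \cite{Cr} certain blocks in type $B$. We know of no categorical statement for any family of nonlinear groups.

We now describe our results. Let $G_\bR$ be a real form of a simple, simply connected complex group. Assume that $\pi_1(G_\bR)\neq 1$, and let $\tilde G$ be the connected double cover of $G_\bR$. We do not assume that $G_\bR$ is quasi-split. Fix a block $\fB$ of genuine Harish-Chandra modules for $\tilde G$, with arbitrary generalized infinitesimal character, and write $L_\ga$, $\ga\in\fB$, for its irreducible objects.

In \S\ref{sec:first} we construct from $\fB$ a complex reductive group $\check G$, a finite cover $\check K$ of a symmetric subgroup, and a half-integral twist $\kappa$. We also single out a block $\check\fB$ of $\kappa$-twisted $\check K$-equivariant sheaves on the flag variety of $\check G$, or on a partial flag variety if the infinitesimal character is singular. Let $\bE$ be the equivariant extension algebra of the sum of the simple perverse sheaves in $\check\fB$. An $\bE$-module is \emph{nilpotent} if it is finite dimensional and killed by all elements of large degree.

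\begin{thm}\label{thm:intro1}
The category of Harish-Chandra modules in $\fB$ is equivalent to the category of nilpotent right $\bE$-modules.
\end{thm}

The precise statement is Theorem \ref{thm:first}. In particular, we get a bijection $L_\ga\mapsto \IC_\ga=\IC(O_\ga,\cL_\ga)$ between the simple objects on the two sides. Write $M_\ga$ for the standard module with Langlands quotient $L_\ga$.

\begin{thm}\label{thm:intro2}
The equivalence sends $M_\ga$ to the module $\bigoplus_\de\Hom(\cH^\bullet(\IC_\de)|_{O_\ga},\cL_\ga)$.
\end{thm}

This is Theorem \ref{thm:second} below. It has the following numerical consequence.

\begin{cor}[Vogan duality]\label{cor:intro}
In the Grothendieck group of $\check\fB$,
\[
[\IC_\de]=\sum_\ga(-1)^{\dim O_\de-\dim O_\ga}\,[M_\ga:L_\de]\,\big[j_!\cL_\ga[\dim O_\ga]\big].
\]
\end{cor}

By Beilinson--Bernstein localization, $\check\fB$ describes Harish-Chandra modules for a cover of a real form of $\check G$. The corollary says that the multiplicity matrices of the two real groups are inverse transposes of each other, up to signs. It appears to be new in type $F_4$ and for the odd spin groups in general. We make no claim about covers of degree greater than two.

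The proofs in \cite{BV, IY} take the combinatorics of Vogan duality as input. That input is not available to us, and we argue in the opposite direction. Soergel bimodules for the integral Weyl group act on the projective objects of $\fB$ and on the semisimple complexes of $\check\fB$. In \S\ref{sec:third} we list four properties of such a module category, and call a category with these properties a \emph{model}.

\begin{thm}\label{thm:intro3}
Any two models attached to the block $\fB$ are equivalent.
\end{thm}

This is made precise in Theorem \ref{thm:third}. Two points in the proof deserve mention.

First, a non-integral real root can cause reducibility for a nonlinear group, as it does for the oscillator representation of $\widetilde{SL}_2(\bR)$. Wall-crossing functors do not see such roots. We therefore need one generating projective for each chamber of a hyperplane arrangement that is finer than the integral one.

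Second, if $G_\bR$ is not quasi-split, then translation to the most singular infinitesimal character kills every module, so the usual Soergel functor is zero. We translate instead to a face determined by the Satake diagram, on which only one parabolic Verma module survives.

Several of our tools are borrowed. Recovering a category from its localizations in codimension one is the method of Andersen, Jantzen and Soergel \cite{AJS}, and was applied to real groups in \cite{IY}. Lemma \ref{lem:localize} is the localization of the antispherical category of Libedinsky and Williamson \cite{LW}. Axiom (A3) is modelled on Irving's description of the socles of parabolic Verma modules \cite{Ir}. The weight arguments in \S\ref{subsec:sheaves} follow Ginzburg \cite{Gi} and Kato \cite{Ka}, and the length function in \S\ref{subsec:lengths} follows Renard and Trapa \cite{RT00, RT05}.

All sheaves have complex coefficients. Weights are those of twisted mixed Hodge modules, as in \cite{DV1}.

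The paper is organized as follows. The three main theorems are stated in \S\S\ref{sec:first}, \ref{sec:second} and \ref{sec:third}. We prove the third in \S\ref{sec:proof third}, the first in \S\ref{sec:proof first} and the second in \S\ref{sec:proof second}.

\section{The first main theorem}\label{sec:first}

In this section, we construct the dual of a block. We recall some facts about covers in \S\ref{subsec:covers}. In \S\S\ref{subsec:ps}--\ref{subsec:walls} we attach a hyperplane arrangement to a principal series. The dual group is built in \S\ref{subsec:dual}, and the theorem is stated in \S\ref{subsec:first}.

\subsection{Nonlinear double covers}\label{subsec:covers}

Let $\theta$ be the Cartan involution. Let $\Phi$ and $Y$ be the roots and the coroot lattice of a $\theta$-stable Cartan subgroup. Normalize the invariant form on $Y$ so that short coroots have square length $2$. Put $n_\al=2$ if $\al$ is long or $\Phi$ has type $G_2$; in the simply laced case all roots count as long. Otherwise put $n_\al=1$, and note that $(\check\al,Y)\subset2\bZ$.

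We use the following standard fact \cite{Ad, ABPTV}.
\begin{itemize}
\item[(M)] A real form has a nonlinear double cover if and only if it has a real or non-compact imaginary root with $n_\al=2$. For any real or non-compact imaginary root $\al$, this cover is non-trivial over the corresponding $SL_2(\bR)$ if and only if $n_\al=2$.
\end{itemize}

It follows that, for $\mu\in Y$, the loop $\mu+\theta\mu$ lifts to a closed loop in $\tilde G$ if and only if $(\mu,\theta\mu)$ is even. Indeed, both obstructions are additive in $\mu$, so we may take $\mu=\check\al$ with $\al$ long. Both vanish if $\al$ is real or imaginary, or if $\al$ and $\theta\al$ generate $SL_2(\bC)$. In the remaining case $\al$ and $\theta\al$ generate $SL_3(\bR)$ or $SU(2,1)$, the loop generates the fundamental group, and neither obstruction vanishes.

Hence the infinitesimal character $\la$ of any genuine standard module attached to this Cartan subgroup satisfies
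\begin{equation}\label{eq:genuine}
\langle\la,\mu+\theta\mu\rangle\equiv\tfrac12(\mu,\theta\mu)\mod\bZ\qquad(\mu\in Y).
\end{equation}

\subsection{Principal series}\label{subsec:ps}

From now on $H$ is a maximally split Cartan subgroup. Let $V=\mathfrak h^*$, and let $\fa\subset V$ be the $(-1)$-eigenspace of $\theta$. The imaginary roots $\Phi_m$ are those whose coroots vanish on $\fa$. Fix a positive system $\Phi_m^+$, with half sums of roots and coroots $\rho_m$ and $\check\rho_m$. Let $\Omega$ be the group of elements of $W(\Phi)$ that commute with $\theta$ and preserve $\Phi_m^+$. This is the little Weyl group.

\begin{lem}\label{lem:xi}
There is a $\theta$-fixed coweight $\xi$ that is the only element of its $W(\Phi)$-orbit to be strictly dominant for $\Phi_m^+$. In particular, $\Omega$ fixes $\xi$.
\end{lem}
\begin{proof}
We take $\xi=\check\rho_m+\zeta$, with $\zeta=0$ if $\check\rho_m$ is integral. The Satake diagrams show that $\check\rho_m$ fails to be integral only for $SU(p,q)$ with $p-q$ even and non-zero, for $\Spin^*(4k+2)$, and for $E_{6(-14)}$. In these cases it is half-integral on exactly two simple roots. These are exchanged by $-\theta$ modulo $\Phi_m$ and have coefficient $1$ in the highest root. Let $\zeta$ be half the difference of their fundamental coweights.

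In every case $\xi$ is integral and $\theta$-fixed, $\zeta$ is orthogonal to $\Phi_m$, and $|\langle\al,\zeta\rangle|<1$ for all roots $\al$. The last condition makes $\zeta$ the unique shortest element of $\zeta+Y$. Suppose that $w\xi=\check\rho_m+\zeta'$ is strictly dominant for $\Phi_m^+$. Then $\zeta'\in\zeta+Y$ is dominant for $\Phi_m^+$, so
\[
|\check\rho_m|^2+|\zeta|^2=|w\xi|^2\geq|\check\rho_m|^2+|\zeta'|^2.
\]
Hence $\zeta'=\zeta$.
\end{proof}

Let $\tau$ be an irreducible genuine representation of the preimage $\tilde H$ of $H_\bR$, such that $\la=d\tau+\rho_m$ is regular and dominant for $\Phi_m^+$. Put
\[
\Phi_\la=\{\al\mid\langle\la,\check\al\rangle\in\bZ\}\ \subset\ \Phi'=\{\al\mid\langle\la,n_\al\check\al\rangle\in\bZ\}.
\]
Both root systems contain $\Phi_m$. By \eqref{eq:genuine}, $\theta$ preserves $\Phi'$, although it need not preserve $\Phi_\la$. We write $W$ for the Weyl group of $\Phi_\la$, and $\Phi_\la^+$ for the positive system defined by $\la$.

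Let $\cZ$ be the set of positive systems of $\Phi_\la$ that contain $\Phi_m^+$. For $z\in\cZ$, let $\iota_z\in W$ be the element carrying $z$ to $\Phi_\la^+$, and put
\[
\tau_z=\tau\otimes(\iota_z^{-1}\la-\la).
\]
Each $\tau_z$ is the highest weight space of an irreducible representation of the Levi factor of a minimal parabolic subgroup. So it defines principal series representations with infinitesimal character $\la$.

Let $\fB$ be the set of composition factors of these principal series, for all $z\in\cZ$. We will see in \S\ref{subsec:HC} that $\fB$ is a union of blocks, and that every genuine block with regular infinitesimal character occurs in some $\fB$. Our theorems pass to direct factors, so we simply call $\fB$ a block. Finally, put
\[
\Ga=\{g\in\Omega\cap W\mid g\tau\cong\tau\otimes(g\la-\la)\}.
\]

\subsection{Walls and chambers}\label{subsec:walls}

A \emph{wall} is a hyperplane $\om\subset\fa$ cut out by the coroot of some $\al\in\Phi'-\Phi_m$. We write $a_\om$ for a linear equation of $\om$, and $r_\om\in\Omega$ for the reflection in it. The walls divide the real points of $\fa$ into \emph{chambers}.

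A chamber $C$ defines two positive systems of $\Phi'$ containing $\Phi_m^+$. For $\nu\in C$, the system $x_C$ orders the roots lexicographically by $(\nu,\xi)$, and the system $y_C$ orders them by $(\xi,\nu)$. We use the same letter for a positive system of $\Phi'$ and for its intersection with $\Phi_\la$, and we abbreviate $\iota_{x_C}$ to $\iota_C$.

A wall determines a Levi subgroup of semisimple real rank one. For the groups that have a nonlinear cover, its non-compact simple factor is locally $SO(2k,1)$, $SO(2k+1,1)$, or $SU(k,1)$ with $k\geq2$. The roots of this factor orthogonal to $\xi$ form a system of type $A_1$, $A_1\times A_1$ or $A_2$ respectively. In the first two cases this holds because $r_\om$ fixes $\xi$. In the third it follows from the uniqueness in Lemma \ref{lem:xi}. Let $\Xi_\om$ be the intersection of this system with $\Phi'$.

A real root $\be\in\Phi'$ is \emph{odd} in two cases: if $n_\be=2$ and $\be\notin\Phi_\la$, or if $n_\be=1$ and the rank one principal series attached to $\be$ and $\tau$ is reducible. This is the usual parity condition. It is unchanged if $\tau$ is replaced by $\tau_z$.

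By \eqref{eq:genuine}, every wall has one of the following six types. Here $N_\om$ is the number of positive integral roots in $\Xi_\om$, and the last column defines $d_\om$.
\[
\begin{array}{c|l|c|c}
\text{type}&\Xi_\om&N_\om&d_\om\\ \hline
1&A_1,\text{ integral, not odd}&1&0\\
2&A_1,\text{ integral, odd}&1&1\\
3&A_1,\text{ not integral}&0&1\\
4&A_1\times A_1,\text{ not integral}&0&0\\
5&A_1\times A_1,\text{ integral}&2&1\\
6&A_2,\text{ exactly one simple root integral}&1&1
\end{array}
\]
We call $\om$ \emph{compact} if $d_\om<N_\om$ (types 1 and 5), and \emph{metaplectic} if $d_\om>N_\om$ (type 3). Let $\Ga_0\subset\Omega\cap W$ be the group generated by the reflections in compact walls.

\subsection{Dual data}\label{subsec:dual}

In this subsection, we construct the dual group.

\begin{defn}\label{defn:dual}
A \emph{dual datum} consists of the following.
\begin{itemize}
\item A connected reductive group $\check G$ with a Cartan subgroup $\check H$ whose Lie algebra is $V$ and whose roots are the $n_\al\check\al$, $\al\in\Phi'$. We label these roots by $\Phi'$.
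\item An involution $\check\theta$ of $\check G$ acting on $V$ by $-\theta$, whose non-compact imaginary roots are the odd roots.
\item A homomorphism from an algebraic group $\check K$ onto an open subgroup of $\check G^{\check\theta}$, with finite central kernel.
\item A rational weight $\kappa\in V^*$ whose value $\kappa_\al$ on the coroot labelled by $\al$ is congruent to $\langle\la,\check\al\rangle$ modulo $\bZ$.
\item An irreducible representation $\check\tau$, with differential $\kappa|_\fa$, of the preimage $\check T$ of $\check H$ in $\check K$.
\end{itemize}
For a real root $\al$ of any $\check\theta$-stable Cartan subgroup, lift the path from $1$ to $-1$ in the corresponding $SO(2)\subset SL_2$ to $\check K$, and let $\check m_\al$ be its endpoint. We require:
\begin{itemize}
\item[(D1)] if $n_\al=2$, then the central element $\check m_\al^2$ acts on $\check\tau$ by $-1$;
\item[(D2)] if $\al\in\Phi_m$ and $n_\al=1$, then $\check m_\al$ acts on $\check\tau$ by $-(-1)^{\kappa_\al}$.
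\end{itemize}
Let $\check\Ga$ be the group of $g\in\Omega\cap W$ that have a representative in $\check K$ and satisfy $g\check\tau\cong\check\tau\otimes(g\kappa-\kappa)$.
\end{defn}

For any dual datum, both $\Ga$ and $\check\Ga$ contain $\Ga_0$. This follows from Lemma \ref{lem:wall} and Propositions \ref{prop:HC model} and \ref{prop:sheaf model}, whose proofs do not use the next statement.

\begin{prop}\label{prop:dual}
We have $[\Ga:\Ga_0]\leq2$, and there is a dual datum with $\check\Ga=\Ga$.
\end{prop}
\begin{proof}
The central torus of $\check G$ plays no role, and we omit it. There are three cases.

\emph{Simply laced groups.} Let $\check G$ be simply connected with root lattice $Y'\subset Y$, and let $\kappa$ be the restriction of $\la$ to $Y'$. The Frenkel--Kac construction \cite{FK} lifts $-\theta$ to an automorphism of $\check G$. The lift determines a character $\chi$ of the fixed sublattice of $Y'$, which gives its eigenvalues on the imaginary root spaces. The lift is an involution if and only if $\chi(\mu-\theta\mu)=(-1)^{(\mu,\theta\mu)}$ for all $\mu\in Y'$. Composing with an element of $\check H$, we can arrange that $\chi=e^{2\pi i\la}$. The condition then holds by \eqref{eq:genuine}, and this defines $\check\theta$.

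On each simple factor of the resulting real form, take the nonlinear double cover if there is one. This defines $\check K$. The fixed sublattice is generated by the imaginary roots and the elements $\mu+\check\theta\mu$, because $-\check\theta$ permutes a basis of $Y'$ modulo the imaginary roots. By \S\ref{subsec:covers}, $\chi$ is non-trivial on one of these generators exactly when the corresponding loop does not close up in the cover. So $\check T$ has an irreducible representation $\check\tau$ with differential $\kappa|_\fa$ that is genuine on every factor. Condition (D1) follows from (M), and (D2) is empty.

We claim that $\Omega\cap W=\Ga_0$, so that $\Ga=\check\Ga=\Ga_0$. The roots orthogonal to $\xi$ form a $\theta$-stable system without imaginary roots, whose Weyl group contains $\Omega$. Let $\Phi^\flat$ consist of those of its roots with $(\al,\theta\al)$ even. This only removes the middle coordinate from each factor $A_{2k}$ on which $-\theta$ acts non-trivially. So $\Phi^\flat$ is a Levi subsystem, and its Weyl group still contains $\Omega$. By \eqref{eq:genuine}, $\Phi^\flat\cap\Phi_\la$ is $\theta$-stable. Thus $\Omega\cap W$ is the fixed subgroup of a diagram automorphism of $W(\Phi^\flat\cap\Phi_\la)$. It is generated by elements $s_\be$ with $\be$ real and $s_\al s_{\theta\al}$ with $\al\perp\theta\al$. These are reflections in walls of types 1 and 5.

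\emph{Split groups of types $C$, $F$ and $G$.} Let $Y_2=\{\mu\in Y\mid(\mu,Y)\subset2\bZ\}$. In these types $Y_2$ is the weight lattice of the root system $\{n_\al\check\al\mid\al\in\Phi\}$. The representation $\tau$ is determined by $\la$ and a genuine character of the preimage of $Y_2/2Y\subset H_\bR$. Write this character as the product of a pseudospherical character, which is Weyl group invariant \cite[\S4]{ABPTV}, and a character $\chi$ of $Y_2/2Y$. Put
\[
y=\chi e^{\pi i\la}\in\Hom(Y_2,\bC^\times).
\]
Then $\Ga$ is the stabilizer of $y$ in $W$. Moreover, $y(n_\al\check\al)=\pm1$ exactly for $\al\in\Phi'$, with the value $-1$ exactly on the odd roots. Since $y$ lies in a maximal torus of a simply connected group, its stabilizer is generated by reflections. So $\Ga=\Ga_0$.

Take $\check G$ adjoint and $\check\theta=\operatorname{Ad}(y)$. Define $\kappa$ by $(\kappa,\check\al)=2\langle\la,\check\al\rangle$ for $\al\in\Phi'$, with $6$ in place of $2$ in type $G_2$. This weight is integral on the compact roots, so it integrates to a character $\check\tau$ for some connected finite cover $\check K$. The $SL_2$ of a real root with $n_\al=2$ is conjugate to that of an odd root with $n_\al=2$, on which $\kappa$ is not integral. This gives (D1). The Weyl group of $\check K$ is $\Ga_0$, so $\check\Ga=\Ga_0$.

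\emph{The groups $\Spin(p,q)$ with $p+q$ odd.} Use the usual coordinates, $m$ of which are imaginary. The coordinates with $\la_i\in\frac12\bZ$ span a factor of $\Phi'$ of type $B$ containing $\Phi_m$. The other factors are simply laced, and we treat them as in the first case.

The real coordinates in the factor of type $B$ fall into two classes modulo $\bZ$, of sizes $a,b\geq0$. The short root $e_i$ is odd on the first class and not on the second. The imaginary coordinates are congruent to the first class. On this factor, $\Omega\cap W=W(B_a)\times W(B_b)$ and $\Ga_0=W(D_a)\times W(B_b)$. So $[\Ga:\Ga_0]\leq2$. If $a>0$, each of $\Ga$ and $\check\Ga$ is determined by whether it contains the reflection $s$ in an odd short root.

Let $\check G=SO(U_+\oplus U_-)$, with $\dim U_+=2a+m$ and $\dim U_-=2b+m+1$, and let $\check\theta$ be the evident involution. Choose $\check H$ using $a$ planes in $U_+$, $b$ planes in $U_-$, and $m$ planes spanned by unit vectors $u_j\in U_+$ and $v_j\in U_-$. Let $v_0\in U_-$ be the remaining unit vector. Let $\kappa$ be $\frac12$ on the second class and $0$ elsewhere. Consider the groups
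\[
\check K_0=SO(U_+)\times\Spin(U_-)\ \subset\ \check K_1=\{(g,h)\in O(U_+)\times\Pin(U_-)\mid\det g=\det h\}.
\]
For $\check K_1$, a genuine $\check\tau$ is given by an irreducible module for the Clifford algebra on $v_1,\dots,v_m$. For $\check K_0$, it is given by an irreducible module for the even part. The elements in (D1) and (D2) both equal $-1\in\Spin(U_-)$, so both groups give dual data.

In $\check K_1$, the reflection $s$ has a representative with $h=v_0$. It fixes the class of $\check\tau$ if and only if $m$ is even. In $\check K_0$, it has a representative only if $m>0$, with $h=v_1v_0$. This fixes the class of $\check\tau$ if and only if $m$ is odd. So exactly one of the two groups has $s\in\check\Ga$, and we choose the one with $\check\Ga=\Ga$.
\end{proof}

\subsection{The first main theorem}\label{subsec:first}

Let $R$ be the completion of $\bC[V]$ at $0$, and let $\cS$ be the category of completed Soergel bimodules for $W$. For a simple reflection $s$, write $B_s=R\otimes_{R^s}R$. The category $\cS$ acts on both sides of the duality.

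On the side of representations, $R$ is the completed center of the enveloping algebra. The category $\cS$ is equivalent to the monoidal category of projective functors at $\la$ that come from representations of the adjoint group, and $B_s$ is the wall-crossing functor \cite{BG, So92, Vu}.

Fix a dual datum, and let $\cX$ be the flag variety of $\check G$. Let $\fc$ range over the positive systems of $\Phi'$ containing $\Phi_\la^+$. Each $\fc$ identifies $V$ with the abstract Cartan algebra of $\check G$, and so defines a $\kappa$-twisted $\check K$-equivariant derived category $D_\fc$ on $\cX$. We identify twists that differ by the root lattice.

We use the following results of Lusztig and Yun \cite[\S\S5, 9]{LY}. They are stated over finite fields, and hold over $\bC$ with the same proofs since $\kappa$ is rational.
\begin{itemize}
\item The intertwining functors for non-integral simple roots have clean kernels. They are t-exact equivalences, and we use them to identify all the $D_\fc$.
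\item The semisimple complexes in the neutral block of the twisted Hecke category are the Soergel bimodules for $W$. The simple kernel attached to the relative position of two positive systems of $\Phi'$ acts as the indecomposable bimodule attached to the relative position of their integral parts.
\end{itemize}
In particular, if an integral root is simple for $\fc$, then $B_s$ acts on $D_\fc$ as $\pi_s^*\pi_{s*}$, where $\pi_s$ is the corresponding $\mathbb P^1$-fibration.

A positive system $x$ of $\Phi'$ containing $\Phi_m^+$ is a point of $\cX$ fixed by $\check H$. The representation $\check\tau$ defines a twisted local system $\cL_x$ on its orbit $O_x$. This local system belongs to $D_{\fc(x)}$, where $\fc(x)=\iota_x(x)$. Put $\check P_C=\IC(\cL_{x_C})$.

Let $\check\fB$ be the set of simple objects that occur, up to shift, as summands of the objects $B\check P_C$ with $B\in\cS$. Let $\bE$ be the extension algebra of their sum.

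\begin{thm}\label{thm:first}
Suppose that $\check\Ga=\Ga$.
\begin{enumerate}
\item There are no extensions between objects of $\check\fB$ and other simple objects.
\item The category of Harish-Chandra modules with composition factors in $\fB$ is equivalent to the category of nilpotent right $\bE$-modules, compatibly with the action of $\cS$.
\item Let $\la_0\in\la+\bZ\Phi$ be dominant for $\Phi_\la^+$. Suppose that its singular roots are spanned by a set $\Theta$ of simple roots of some $\fc$. Then the translate of $\fB$ to $\la_0$ is equivalent to the category of nilpotent right $\bE_\Theta$-modules. Here $\bE_\Theta$ is the extension algebra of the simple objects on the partial flag variety of type $\Theta$ whose pullbacks lie in $\check\fB$.
\end{enumerate}
\end{thm}

In (3), the twist descends to the partial flag variety after tensoring with a line bundle, for which we may have to pass to a further cover of $\check K$. Every singular block is covered by (3): choose a positive system for which $(\operatorname{Re}\la_0,\operatorname{Im}\la_0)$ is lexicographically dominant, and add a large multiple of $2\rho$ to $\la_0$.

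\section{The second main theorem}\label{sec:second}

In this section, we state the effect of the equivalence on standard modules.

\subsection{Standard modules}\label{subsec:standard}

Let $\Psi$ be a positive system of $\Phi$ containing $\Phi_\la^+$. Then $\la$ is integrally dominant for $\Psi$, so Beilinson--Bernstein localization applies \cite{BB}. It attaches to each $\ga\in\fB$ an orbit $Q_\ga^\Psi$ on the flag variety of $G$, and a twisted local system on this orbit. Let $M_\ga^\Psi$ be the module of global sections of its $!$-extension. This module has $L_\ga$ as its unique irreducible quotient. If $\operatorname{Re}\la$ is dominant for $\Psi$, these are the standard modules of the Langlands classification \cite{HMSW}.

\subsection{The second main theorem}

Let $\fc=\Psi\cap\Phi'$. Write $\IC_\ga=\IC(O_\ga,\cL_\ga)\in D_\fc$ for the simple object that corresponds to $L_\ga$ under Theorem \ref{thm:first}.

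\begin{thm}\label{thm:second}
The equivalence of Theorem \ref{thm:first} sends $M_\ga^\Psi$ to the $\bE$-module
\[
\bigoplus_{\de\in\fB}\Hom\big(\cH^\bullet(\IC_\de)|_{O_\ga},\cL_\ga\big).
\]
Moreover, $\cH^i(\IC_\de)=0$ unless $i\equiv\dim O_\de$ modulo $2$.
\end{thm}

Thus $[M_\ga^\Psi:L_\de]$ is the total multiplicity of $\cL_\ga$ in the cohomology sheaves of $\IC_\de$. Together with the parity statement, this gives Corollary \ref{cor:intro}. At a singular infinitesimal character, the irreducible and standard modules are the translates of $L_\ga$ and $M_\ga^\Psi$, for those $\ga$ such that $\IC_\ga$ is pulled back from the partial flag variety. So the same statements hold there.

\section{The third main theorem}\label{sec:third}

In this section, we state the rigidity theorem. We describe the generic structure of a module category in \S\ref{subsec:generic}, and give the axioms in \S\ref{subsec:models}.

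\subsection{Generic objects}\label{subsec:generic}

Write $B_w$ for the indecomposable Soergel bimodules, and $R_w$ for the standard bimodules. Let $S$ be the completion of $\bC[\fa]$ at $0$, with maximal ideal $\fm$ and fraction field $F$.

The inclusion $\iota_C\colon\fa\to V$ gives a surjection $R\to S$, with kernel $\fq_C$. The simple reflections that fix $\iota_C\fa$ pointwise form a set $I_C$. The map $z\mapsto\iota_z\iota_C^{-1}$ identifies $\cZ$ with the set $W^{I_C}$ of minimal representatives of $W/W_{I_C}$.

Let $\cC$ be an idempotent complete additive category with an action of $\cS$. The ring $R$ acts centrally on $\cC$. Suppose that we are given an object $P_C$ for each chamber $C$, such that the following holds.
\begin{itemize}
\item[(A1)] Every object is a summand of a sum of objects $BP_C$ with $B\in\cS$. We have $\End(P_C)=R/\fq_C=S$, and $\Hom(X,P_C)$ is a free $S$-module of finite rank for all $X$. For $s\in I_C$, we have $B_sP_C=0$.
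\end{itemize}
Form $\cC^\circ$ by inverting the elements of $R^W$ that are non-zero on $\fa$ and then splitting idempotents. We write $\Hom^\circ$ for its morphisms. By (A1) and adjunction, the functor $\cC\to\cC^\circ$ is faithful.

\begin{lem}\label{lem:localize}
Let $\fq=\fq_C$ and $I=I_C$. For a Bott--Samelson bimodule $B$, the localization $B_\fq=B\otimes_RR_\fq$ is a direct sum of bimodules $(R_wM)_\fq$, where $w\in W^I$ and $M$ is a Bott--Samelson bimodule for $W_I$.
\end{lem}
\begin{proof}
We compute $B_sR_wM$. Put $t=w^{-1}sw$. If $sw\notin W^I$, then $t\in I$ and $B_sR_wM=R_wB_tM$. Otherwise the equation of the mirror of $t$ acts invertibly on $M_\fq$, so $(B_sR_wM)_\fq=(R_wM)_\fq\oplus(R_{sw}M)_\fq$.
\end{proof}

Morphisms of bimodules commute with localization. So the functor $B\mapsto BP_C\in\cC^\circ$ extends to summands of the $B_\fq$. It kills $(R_wM)_\fq$ unless $M=R$. For $z\in\cZ$ and $w=\iota_z\iota_C^{-1}$, put
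\[
P_C(z)=R_wP_C\in\cC^\circ .
\]
As an $R$-module, this object is supported on $\iota_z\fa$. Every $BP_C$ is a direct sum of such objects. If $z'$ is the neighbor of $z$ with $\iota_{z'}=s\iota_z$, then
\begin{equation}\label{eq:generic}
B_sP_C(z)=\begin{cases}P_C(z)\oplus P_C(z'),&\text{if }z'\in\cZ,\\0,&\text{otherwise.}\end{cases}
\end{equation}

The object $P_C(z)$ occurs once in $B_wP_C$. Define a lattice $\Delta(C,z)$ in $P_C(z)$ to be the functor
\[
X\mapsto\operatorname{im}\big(\Hom(X,B_wP_C)\to\Hom^\circ(X,P_C(z))\big).
\]
Here $B_w$ may be replaced by the Bott--Samelson bimodule of any reduced word for $w$. A morphism of lattices is a morphism in $\cC^\circ$ that carries one into the other.

\subsection{The third main theorem}\label{subsec:models}

Let $w_C=\iota_{-C}\iota_C^{-1}$. This is the longest element of $W^{I_C}$.

\begin{defn}
Let $\Ga$ be a subgroup of $\Omega\cap W$ that preserves the types of the walls. We call $(\cC,\{P_C\})$ a \emph{model with group $\Ga$} if it satisfies (A1) and the following.
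\begin{itemize}
\item[(A2)] For $g\in\Omega\cap W$, we have $P_C\cong P_{gC}$ if $g\in\Ga$, and $\Hom(P_C,P_{gC})=0$ otherwise.
\item[(A3)] For all $X$, the map $\Hom(X,P_C)\to\Hom(B_{w_C}X,B_{w_C}P_C)$ of free $S$-modules is injective modulo $\fm$.
\item[(A4)] If $C$ and $C'$ are adjacent along $\om$, then the composites
\[
\Delta(C,y_C)\to\Delta(C',y_C)\to\Delta(C,y_C)
\]
span the ideal $a_\om^{d_\om}S$.
\end{itemize}
\end{defn}

\begin{thm}\label{thm:third}
Let $(\cC,\{P_C\})$ and $(\cC',\{P'_C\})$ be models with the same group $\Ga$, and suppose that $\Ga/\Ga_0$ is cyclic. Then there is an equivalence of $\cS$-module categories $\cC\to\cC'$ that sends $P_C$ to $P'_C$.
\end{thm}

\section{Proof of Theorem \ref{thm:third}}\label{sec:proof third}

In this section, we attach to a model an algebra $\La$, by translating to the face determined by $\xi$ (\S\ref{subsec:Lambda}). We compute $\La$ along each wall in \S\ref{subsec:onewall} and globally in \S\ref{subsec:glue}. In \S\ref{subsec:recover} we recover the model from $\La$.

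\subsection{The singular algebra}\label{subsec:Lambda}

Suppose that $\Hom^\circ(P_C(z),P_{C'}(z'))\neq0$. Then $\iota_z\fa=\iota_{z'}\fa$, so $z'=gz$ for a unique $g\in\Omega\cap W$. The functors $R_w$ canonically identify the spaces
\[
A_g(C,C')=\Hom^\circ(P_C(z),P_{C'}(gz))
\]
for different $z\in\cZ$. We say that elements of $A_g$ have degree $g$. Degrees multiply under composition, and $hf=g(f)h$ for $h\in A_g$ and $f\in F$.

By (A1), $A_1(C,C)=F$. By (A4), $A_1(C,C')$ therefore contains an isomorphism when the chambers are adjacent, and hence always. By (A2), $A_g(C,C')$ is then one dimensional over $F$ for $g\in\Ga$, and zero otherwise.

Let $J$ be the set of simple reflections that fix the dominant $W$-conjugate of $\xi$. Let $w_J$ be the longest element of $W_J$, and put $B_J=B_{w_J}=R\otimes_{R^{W_J}}R$. This is a coalgebra in $\cS$, with comultiplication $f\otimes g\mapsto f\otimes1\otimes g$. So the spaces $\Hom(B_JX,X')$ are the morphisms of a category.

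Let $u_C=\iota_{y_C}\iota_C^{-1}$, and put
\[
Y_C=B_{u_C}P_C,\qquad\La(C,C')=\Hom(B_JY_C,Y_{C'}).
\]

\begin{lem}\label{lem:Lambda}
\begin{enumerate}
\item The space $\La(C,C')$ is a free $S$-module, and $F\otimes_S\La(C,C')=\bigoplus_{g\in\Ga}A_g(C,C')$, compatibly with composition.
\item The $R$-module $\Hom(B_JY_C,B_JY_{C'})$ is spanned by the morphisms induced by $\La(C,C')$.
\item For $B\in\cS$, the bimodule $B_JB$ is a sum of copies of $B_{w_Ju_C}$ and of bimodules that kill $P_C$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{lem:xi}, $\xi$ is dominant for $z\in\cZ$ if and only if $\iota_z\Phi_m$ contains no root of $W_J$.

The object $B_JP_C(z)$ does not change when $z$ crosses a wall labelled by $J$. By \eqref{eq:generic}, it vanishes if such a crossing leaves $\cZ$. So it vanishes unless $\xi$ is dominant for $z$. The only summand of $Y_C$ with this property is $P_C(y_C)$, since $u_C$ is minimal in $W_Ju_C$. On this summand $B_J$ acts as $\bigoplus_{w\in W_J}R_w$, with the comultiplication given by the group law. Since $\Ga$ fixes $\xi$, this proves (1).

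For (2), let $\{e_i\}$ be a basis of $R$ over $R^{W_J}$, and let $\partial_J$ be the Demazure operator. The maps $f\otimes g\otimes h\mapsto f\partial_J(e_ig)\otimes h$ identify $B_JB_J$ with a sum of copies of $B_J$. By adjunction, $\Hom(B_JX,B_JX')=\bigoplus_ie_i\Hom(B_JX,X')$.

For (3), every summand of $B_JB$ has the form $B_v$ with $v$ longest in $W_Jv$. It kills $P_C$ unless $v\in W^{I_C}$. In that case $v$ sends no root of $W_{I_C}$ to a root of $W_J$. So $v=w_Ju_C$ by the first sentence of the proof.
\end{proof}

Put $\La_g=\La\cap A_g$. For $g\in\Ga$ this is a saturated rank one submodule of a free module, so it is free of rank one.

\subsection{A single wall}\label{subsec:onewall}

Let $C$ and $C'$ be adjacent along $\om$. Write $a$, $r$, $N$, $d$ for $a_\om$, $r_\om$, $N_\om$, $d_\om$, and let $\fp=aS$.

\begin{lem}\label{lem:wall}
\begin{enumerate}
\item The modules $\La_1(C',C)$ and $\La_1(C,C')$ have generators whose product is $a$ if $\om$ is metaplectic, and $1$ otherwise.
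\item If $\om$ is not compact, then $\La(C,C)_\fp\cap(A_1\oplus A_r)$ is the sum of its homogeneous parts.
\item If $\om$ is compact, then $r\in\Ga$. There is an invertible $t\in\La_r(C,C)$, with $t^2\equiv1$ modulo $a$, such that $\La(C,C)_\fp\cap(A_1\oplus A_r)$ is spanned by $1$ and $a^{-1}(1-t)$.
\end{enumerate}
\end{lem}
\begin{proof}
The integral roots of $\Xi_\om$ define a subset $J'\subset J$ of $N$ commuting reflections. The map $B_J\to B_{J'}$ is a morphism of coalgebras. For the chambers $C$ and $C'$, let $\La''\subset\La$ be the image of $\Hom(B_{J'}Y_\bullet,Y_\bullet)$. It is closed under composition, and involves only the degrees $1$ and $r$.

After localizing $B_J$ on the left at the prime given by $\om$, the bimodule $B_{J'}$ becomes the direct summand supported on the graphs of $W_{J'}$. Hence
\begin{equation}\label{eq:local}
\La''_\fp=\La_\fp\cap(A_1\oplus A_r).
\end{equation}

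Next we translate (A4). The lattices $\Delta(C,y_C)$ and $\Delta(C',y_C)$ are the images of $Y_C$ and $B_{J'}Y_{C'}$. So the morphisms from the second to the first are the elements of $\La''(C',C)\cap A_1$. The morphisms from the first to the second are the components of morphisms $Y_C\to B_{J'}Y_{C'}$. The unit $R\to B_{J'}$ acts generically by the product of the $N$ positive coroots of $J'$, which restricts to a multiple of $a^N$. By adjunction, these components therefore form the module $a^N\operatorname{pr}_1\La''(C,C')$, where $\operatorname{pr}_1$ is the projection to $A_1$. Thus
\[
\big(\La''(C',C)\cap A_1\big)\cdot\operatorname{pr}_1\La''(C,C')=a^{d-N}S.
\]
Both factors are then invertible modules. We choose generators $f$ and $h$ for them, with $fh=a^{d-N}$. Since $ax+xa=2a\operatorname{pr}_1(x)$ for $x\in\La''$, we have $ah\in\La''$.

Suppose first that $\om$ is compact, so that $f\cdot ah=1$. This gives (1). Since $\La_1(C,C)=S$, we have $h\notin\La''$. So $r\in\Ga$, and $\La''(C,C)$ contains an element $a^{-1}(1-t)$ with $t$ of degree $r$. Its square is $a^{-2}(1-t^2)$, so $t^2\equiv1$ modulo $a$. The module \eqref{eq:local} lies between $S_\fp\oplus S_\fp t$ and $a^{-1}(S_\fp\oplus S_\fp t)$, and does not contain $a^{-1}$. This proves (3).

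Now suppose that $\om$ is not compact. We claim that $h\in\La''$. This is clear if $r\notin\Ga$. If $r\in\Ga$, then $\om$ has type 2, so $fh=1$. By (A2), there is an invertible $\varrho\in\La''(C,C')$ of degree $r$. The element $\varrho f\varrho$ generates $\La''(C,C')\cap A_1$, so it is a unit times either $h$ or $ah$. In the second case $(f\varrho)^2$ would be a unit times $a$. But $(f\varrho)^2$ commutes with $f\varrho$, so it is $r$-invariant, which a unit times $a$ is not. This proves the claim.

The claim and \eqref{eq:local} give (2), and show that $f$ and $h$ generate $\La_1$ at $\fp$. They are invertible at all other primes of height one, so they generate $\La_1$. This proves (1).
\end{proof}

\subsection{Gluing}\label{subsec:glue}

In this subsection, we compare the algebras $\La$ and $\La'$ of the two models.

\begin{prop}\label{prop:glue}
There are $F$-linear isomorphisms $A_g(C,C')\cong A'_g(C,C')$ that are compatible with composition and carry $\La(C,C')$ onto $\La'(C,C')$.
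\end{prop}
\begin{proof}
Multiply the generators of Lemma \ref{lem:wall}(1) along a minimal gallery from $C$ to $C'$. At each prime of height one, at most one factor fails to be invertible. So the product generates $\La_1(C,C')$.

Fix a chamber $C_0$. Use generators of the modules $\La_1(C_0,C)$ to identify every $A_g(C,C')$ with $A_g=A_g(C_0,C_0)$. Then $\La_1(C,C')$ is generated by the product of the $a_\om$ over the metaplectic walls that separate $C$ from both $C_0$ and $C'$.

By (A2), $\La_g(C,gC)$ contains an invertible element for each $g\in\Ga$. Let $t_g\in A_g$ be such an element for $C=C_0$. These invertible elements carry generators of $\La_1$ to generators of $\La_1$. It follows that
\[
\La_g(C,C')=S\,m\,t_g\qquad\text{and}\qquad t_gt_{g'}\in S^\times m'\,t_{gg'},
\]
where $m$ and $m'$ are monomials in the $a_\om^{\pm1}$, for $\om$ metaplectic. These monomials do not depend on the model.

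Let $E$ be the set of pairs $(g,\varphi)$, where $g\in\Ga$ and $\varphi\colon A_g\to A'_g$ is $F$-linear with $\varphi(t_g)\in S^\times t'_g$. Composition makes $E$ a group, which is an extension of $\Ga$ by $S^\times$. A splitting of this extension gives isomorphisms $A_g\cong A'_g$ that are compatible with composition and identify all the $\La_g$ with the $\La'_g$.

Let $\om$ be a compact wall, with elements $t$ and $t'$ as in Lemma \ref{lem:wall}(3). Call $(r_\om,\varphi)$ \emph{admissible} if $\varphi(t)\equiv t'$ modulo $a_\om$. This says exactly that $1\oplus\varphi$ identifies the two modules in Lemma \ref{lem:wall}(3). So the condition is independent of the adjacent chamber, and is preserved by conjugation in $E$. The admissible elements over $r_\om$ form a coset of $1+a_\om S$, and their squares lie in $1+a_\om S$.

We claim that some splitting is admissible on every compact wall. The quotient $\bar E=E/(1+\fm)$ is a central extension of $\Ga$ by $\bC^\times$. In $\bar E$, the admissible elements define an involution lifting each reflection of $\Ga_0$, compatibly with conjugation. A finite Coxeter group is presented by its reflections, subject to the relations $r^2=1$ and the conjugation relations. So $\Ga_0$ lifts to a normal subgroup of $\bar E$. Since $\Ga/\Ga_0$ is cyclic, this lift extends to a splitting of $\bar E$. Since $1+\fm$ is uniquely divisible, that splitting lifts to $E$.

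The value of this splitting at $r_\om$ is an admissible element multiplied by some $v\in1+\fm$. Squaring gives $v^2\equiv1$, and hence $v\equiv1$, modulo $a_\om$. This proves the claim.

Use this splitting. Since $\La(C,C')$ is free, it suffices to compare the localizations at each prime $\fp$ of height one. The graphs of $g,g'\in\Ga$ meet over $\fp$ only if $g'g^{-1}$ lies in the inertia group of $\fp$. So the bimodule $\La(C,C')_\fp$ is the direct sum of its intersections with the sums of the $A_g$ over cosets of this group.

If the inertia group is trivial, we are done. Otherwise it is $\{1,r_\om\}$, where $\fp=a_\om S$ for a wall $\om$ that is not metaplectic. The generators of all the $\La_g$ are then invertible at $\fp$, so the comparison reduces to Lemma \ref{lem:wall}(2) and (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:third}}\label{subsec:recover}

Fix decompositions as in Lemma \ref{lem:localize}. Then a morphism $BP_C\to B'P_{C'}$ in $\cC^\circ$ is a matrix with entries in the spaces $A_g(C,C')$. Morphisms of bimodules act by matrices over $F$ that depend only on the bimodules. An object of $\cS$ acts on the entries through the functors $R_w$, up to changes of basis of the same kind. So Proposition \ref{prop:glue} gives an equivalence of $\cS$-module categories $\cC^\circ\to\cC'^\circ$ that sends $P_C$ to $P'_C$.

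We must show that this equivalence matches the morphisms of $\cC$ with those of $\cC'$. By adjunction, it suffices to consider $f\in\Hom^\circ(BP_C,P_{C'})$. The map in (A3) is a split injection. So $f$ lies in $\cC$ if and only if $B_{w_{C'}}f$ does.

Since $w_Ju_{C'}$ belongs to $W^{I_{C'}}$, it is a final segment of the longest element $w_{C'}$. So $B_{w_{C'}}$ is a summand of $B''B_JB_{u_{C'}}$ for some $B''\in\cS$. Therefore $f$ lies in $\cC$ if and only if
\[
B_JB_{u_{C'}}f\colon B_JB_{u_{C'}}BP_C\to B_JY_{C'}
\]
does.

By Lemma \ref{lem:Lambda}(3), morphisms of bimodules identify the source with a sum of copies of $B_JY_C$. By Lemma \ref{lem:Lambda}(2), the condition is then that each component lies in the $R$-span of $\La(C,C')$. This condition is the same in the two models. \qed

\section{Proof of Theorem \ref{thm:first}}\label{sec:proof first}

In this section, we check the axioms for Harish-Chandra modules in \S\ref{subsec:HC} and for sheaves in \S\ref{subsec:sheaves}. In \S\ref{subsec:descent} we show that the sheaves form a block. We finish the proof in \S\ref{subsec:end}.

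\subsection{Harish-Chandra modules}\label{subsec:HC}

We work with finitely generated modules over the enveloping algebra, completed along its center at $\la$. This category has enough projectives. Its objects of finite length are the Harish-Chandra modules with generalized infinitesimal character $\la$. They are the finite dimensional right modules over the endomorphism ring of a projective generator.

For a chamber $C$, choose a minimal parabolic subgroup whose Weyl chamber lies in $C$. For $z\in\cZ$, let $I(C,z)$ be the principal series induced from $\tau_z\otimes S$, where the split torus acts on $S$ by the tautological deformation. This module is flat over $S$. Put $P_C=I(C,x_C)$, and let $\cC$ be the category generated by these objects under $\cS$.

We need the classical description of principal series for $SO(n,1)$ and for the covers of $SU(n,1)$ \cite{Kr, BOO}. The $K$-types have multiplicity one. On two neighboring $K$-types, the eigenvalues of the intertwining operator have ratio $(c+\nu)/(c-\nu)$ for a constant $c$. This ratio has a zero or a pole exactly when the two $K$-types lie in different composition factors.

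A rank one principal series is irreducible if $\Phi'$ contains no non-imaginary root of the rank one subgroup. Thus $I(C,z)$ does not depend on the choice of parabolic subgroup. For a wall $\om$ of $C$ and the parameter $\tau_{y_C}$, the rank one principal series is:
\begin{itemize}
\item irreducible in types 1 and 4;
\item of length two in types 3, 5 and 6;
\item an extension of the Langlands quotient by two discrete series in type 2.
\end{itemize}
Consequently, the normalized intertwining operator $I(C,y_C)\to I(C',y_C)$ is non-zero modulo $\fm$, and its inverse has a pole of order exactly $d_\om$ along $\om$ and no other pole.

\begin{prop}\label{prop:HC model}
The category $\cC$ consists of the projective objects of $\fB$. It is a model with group $\Ga$.
\end{prop}
\begin{proof}
For $X$ of finite length, let $\mathbf J_C(X)$ be the Jacquet module of the contragredient of $X$, that is, the space of $\mathfrak n$-finite vectors in the $K$-adic completion of $X$. The functor $\mathbf J_C$ is exact and commutes with projective functors \cite[Chapter 4]{Wa}. Frobenius reciprocity gives
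\begin{equation}\label{eq:frobenius}
\Hom(I(C,z),X)=\Hom(\mathbf M(C,z),\mathbf J_C(X)),
\end{equation}
where $\mathbf M(C,z)$ is the deformed parabolic Verma module with parameter $\tau_z$.

For $z=x_C$, the highest weight is integrally dominant. So every vector of that generalized weight is a highest weight vector, and \eqref{eq:frobenius} is exact in $X$. Thus $P_C$ is projective.

The standard filtrations of translates of parabolic Verma modules carry over to principal series. It follows that $B_sP_C=0$ for $s\in I_C$, and that $\Delta(C,z)=I(C,z)$. Flatness shows that $\Hom(X,P_C)$ is free over $S$ for projective $X$.

The Jacquet module of a principal series with parameter $\tau'$ has the same character as the sum of the parabolic Verma modules with parameters $g\tau'$, $g\in\Omega$ \cite{HS}. So the space of maps from $P_C$ to this principal series has dimension one if $\tau_{x_C}\in\Omega\tau'$, and is zero otherwise. Also, $g\tau_z\cong\tau_{gz}$ if and only if $g\in\Ga$. This completes (A1) and proves (A2).

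The same computation shows that the categories $\cC$ attached to two parameters are either equal or orthogonal. By Casselman's theorem, every irreducible module is a quotient of a principal series, and hence of some $BP_C$. This proves the first assertion of the proposition, and the claims about $\fB$ in \S\ref{subsec:ps}.

Axiom (A4) is the statement on intertwining operators above.

For (A3), it suffices to show that $B_{w_C}L\neq0$ for every irreducible submodule $L$ of $P_C/\fm P_C$. Let $L'$ be the irreducible highest weight module with parameter $\iota_C^{-1}\la$, for the Borel subalgebra given by $\Phi_m^+$ and the opposite parabolic subgroup. Frobenius reciprocity shows that the annihilator of $L$ is contained in that of $L'$. So a projective functor that kills $L$ also kills $L'$. But the projective cover of $L'$ in category $\mathcal O$ is obtained by applying $B_{w_C^{-1}}$ to the dominant Verma module \cite{BG}. Hence $B_{w_C}L'\neq0$.
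\end{proof}

\subsection{Twisted sheaves}\label{subsec:sheaves}

Let $\check\cC$ be the category of direct sums of shifts of objects of $\check\fB$, with morphisms $\Hom=\prod_i\Ext^i$. The category $\cS$ acts on $\check\cC$ by the decomposition theorem. In this subsection and the next, the words real, imaginary and complex refer to $\check\theta$.

Every $\check K$-orbit has a transversal slice that is contracted by a one parameter subgroup \cite{MS}. The contraction principle applies to twisted sheaves, since they are monodromic on the slice. So the stalks and costalks of simple objects are pure. This has the following consequences.

\begin{lem}\label{lem:pure}
Let $X$ be a semisimple complex, and let $\cL$ be an irreducible local system on an orbit $j\colon O\to\cX$.
\begin{enumerate}
\item The module $\Ext^\bullet(X,j_*\cL)$ is free over $H^\bullet_{\check K}(O)$, with fiber $\Hom(\cH^\bullet(X)|_O,\cL)$ at the origin.
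\item The map $\Hom(X,\IC(\cL))\to\Hom(X,j_*\cL)$ is surjective. Its kernel consists of the maps that factor through semisimple complexes supported on $\bar O-O$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) holds because the relevant spectral sequence degenerates by purity. The module in (1) is therefore pure. Since the cone of $\IC(\cL)\to j_*\cL[\dim O]$ has strictly larger weights, the map in (2) is surjective.

For the kernel, consider a map $X\to X'$ of semisimple complexes that vanishes outside a closed union of orbits $Z$. Let $i\colon O'\to\cX$ be an open orbit in $Z$. The map gives a morphism $i^*X\to i^!X'$, and $i^*X$ is a sum of shifted local systems. By the surjectivity just proved and its dual, this morphism is also induced by a composite $X\to\IC(i^*X)\to X'$. Subtract this composite, and argue by induction on $Z$.
\end{proof}

For a positive system $x\supset\Phi_m^+$ of $\Phi'$, define a functor on semisimple complexes by
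\[
E_x(X)=\Hom(X,j_*\cL_x).
\]
Its values are free $S$-modules. It is generated by the unit of $E_x(\IC(\cL_x))=S$. We write $B_sE_x$ for $E_x\circ B_s$.

Let $\al$ be a simple real root for some orbit. The orbit meets each line of type $\al$ in a copy of $\bC^\times$. At the two punctures, a twisted local system has exponents $(\kappa_\al\pm k)/2$, where $e^{\pi ik}$ is an eigenvalue of $\check m_\al$. By (D1) and (D2), these exponents are not integers for $\cL_x$ and $\al\in\Phi_m$. So $\pi_{s*}$ kills both standard extensions of $\cL_x$, and $B_sE_x=0$. The other simple roots are covered by the next lemma.

\begin{lem}\label{lem:lines}
Let $x$ and $x'$ be positive systems containing $\Phi_m^+$ that differ by a single root $\be$. Put $a=\check\be|_\fa$.
\begin{enumerate}
\item If $\be$ is complex and not integral, then $E_x\cong E_{x'}$.
\item If $\be$ is imaginary and not integral, then the composites $E_x\to E_{x'}\to E_x$ span $aS$.
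\item If $\be$ is integral, then $B_sE_x$ is generically $E_x\oplus E_{x'}$. Its image in the second summand is a lattice $E\subset E_{x'}$. If $O_{x'}$ is open in $\pi_s^{-1}\pi_s(O_{x'})$, then $E=E_{x'}$. Otherwise the composites $E_{x'}\to E\to E_{x'}$ span $aS$.
\end{enumerate}
\end{lem}
\begin{proof}
The points $x$ and $x'$ lie on a line, on which $\check T$ acts with weight a non-zero multiple of $a$. We restrict all sheaves to this line.

Suppose that $\be$ is not integral. The stalk at $x$ of the intertwined sheaf is the compactly supported cohomology of the complement of $x$. By contraction, this is the costalk at $x'$ of the original sheaf. The maps from costalk to stalk therefore give maps $E_{x'}\to E_x$ and $E_x\to E_{x'}$.

If $\be$ is complex, one of the two points lies in an orbit that is open in the line. At that point costalk and stalk agree up to shift, and this proves (1). If $\be$ is imaginary, then $\IC(\cL_{x'})$ is punctual on the line, so the first map is an isomorphism on this object. The intertwining functor takes the skyscraper at $x'$ to a local system near $x$, so the second map acts on this object by the Euler class $a$. The same holds with $x$ and $x'$ exchanged, and this proves (2).

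Suppose now that $\be$ is integral. Both $B_sE_x$ and $B_sE_{x'}$ are dual to the cohomology of the line. The localization theorem gives the generic decomposition. The projection to the second summand is the counit $B_sE_{x'}\to E_{x'}$. Its composite with the unit is $a$, up to a scalar, and it becomes surjective after applying $B_s$. So $aE_{x'}\subset E$ and $\Hom(E,E_{x'})=S$.

If $O_{x'}$ is open in its saturation, then $\IC(\cL_{x'})$ is a pullback under $\pi_s$. So $E$ contains the generator of $E_{x'}$. Otherwise $O_{x'}$ is a divisor in its saturation. An endomorphism of $\IC(\cL_{x'})$ that factors through a pullback under $\pi_s$ then restricts on $O_{x'}$ to a multiple of the Euler class $a$. So $\Hom(E_{x'},E)=aS$.
\end{proof}

We also need the standard cleanness argument of \cite{LV}.

\begin{lem}\label{lem:clean}
Suppose that $\check\theta\al$ is positive for every simple complex root $\al$ of an orbit $O$. Suppose also that every simple real root is integral, and that $\cL$ has non-integral exponents along it. Then $j_!\cL=j_*\cL$.
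\end{lem}
\begin{proof}
The simple real roots define a partial flag variety, and $O$ is open in the preimage of a closed orbit in it. For each such root, $\pi_{s*}$ kills the cone of $j_!\cL\to j_*\cL$. Suppose that $O'$ is a maximal orbit in the support of this cone. Then $O'$ is not open in the preimage, so one of these maps $\pi_s$ is finite on $O'$. For this $s$, the pushforward of the cone is non-zero, which is a contradiction.
\end{proof}

\begin{prop}\label{prop:sheaf model}
The category $\check\cC$, with the objects $\check P_C$, is a model with group $\check\Ga$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:clean}, $\check P_C$ is clean, so it represents $E_{x_C}$. This gives (A1). For $g\in\Omega\cap W$, the clean objects $\check P_C$ and $\check P_{gC}$ have the same twist. They have the same orbit and local system if $g\in\check\Ga$, and are orthogonal otherwise. This gives (A2).

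For (A4), follow a minimal gallery from $x_{C'}$ to $y_{C'}$. Each root $\be$ that is crossed is positive on $C'$ and negative on $\xi$. So $\be$ is complex, and $\check\theta\be$ stays positive along the gallery. Hence each step moves to the open orbit of a saturation. By Lemma \ref{lem:lines}, $\Delta(C',y_{C'})=E_{y_{C'}}$. In the same way, $\Delta(C,y_C)=E_{y_C}$.

Now continue from $y_{C'}$ to $y_C$, across the roots of $\Xi_\om$, and apply Lemma \ref{lem:lines} at each step.
\begin{itemize}
\item In types 1 and 4, we cross one compact root or two non-integral complex roots. So $\Delta(C',y_C)=E_{y_C}$.
\item In types 2 and 3, we cross one non-compact root, which contributes $a$.
\item In type 5, the first step moves up to an open orbit. The second moves down and contributes $a$.
\item In type 6, we first cross the integral complex root, moving up. We then cross the non-integral imaginary root, which contributes $a$, and finally a non-integral complex root.
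\end{itemize}
This proves (A4).

For (A3), put $x=x_C$, and let $i\colon Z\to\cX$ be the Bruhat cell through $x$ for the Borel subgroup $x_{-C}$. A cocharacter of $\check T$ contracts $Z$ to $x$. The cell is transversal to $O_x$ at $x$, because the roots in $\Phi_m$ are real. By contraction, it is transversal to all orbits. So $H^\bullet(Z,i^!X)$ is the stalk $X_x$ up to shift and twist, and it is pure for $X$ simple.

The kernel of the surjection from the $!$-extension of the local system on $Z$ to $\IC(\bar Z)$ has strictly smaller weights. Hence the map of non-equivariant groups
\[
\Ext^\bullet(\IC(\bar Z),X)\to H^\bullet(Z,i^!X)=X_x
\]
is surjective. Its source is the costalk of $B_{w_C}X$ at $x_{-C}$, and it is natural in $X$.

Suppose that $f\colon X\to\check P_C$ is such that $B_{w_C}f$ vanishes modulo $\fm$. Since $\fm$ acts by zero on the stalk of $\check P_C$, the surjection shows that $f_x=0$. By Lemma \ref{lem:pure}(1), $f$ vanishes modulo $\fm$.
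\end{proof}

\subsection{Descent}\label{subsec:descent}

In any model, consider pairs $(P,\fc)$ with $P$ indecomposable. A \emph{move} on such a pair is one of two operations. We may replace $P$ by an indecomposable summand of $B_sP$, where the root of $s$ is simple for $\fc$. Or we may replace $\fc$ by its neighbor across a non-integral root.

Let $d_\fc(P)$ be the least number of moves needed to reach $(P,\fc)$ from some $(P_C,\fc(x_C))$. The equivalences of Theorem \ref{thm:third} preserve this function. In the next lemma, $d_0$ is the common dimension of the orbits $O_{x_C}$.

\begin{lem}\label{lem:descent}
Let $X=\IC(O,\cL)\in D_\fc$ be a simple object with a non-zero morphism to or from an object of $\check\cC$. Then $X\in\check\fB$ and $d_\fc(X)=\dim O-d_0$.
\end{lem}
\begin{proof}
The stalks and costalks of a simple object contain the same local systems, by Hermitian duality. By purity, $\Hom(X,X')\neq0$ if and only if $X$ and $X'$ share such a local system. So we may assume that there is a morphism from $X$ to an object of $\check\cC$.

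Call a simple root $\al$ a \emph{descent} if it is complex with $\check\theta\al$ negative, or if it is real and $\cL$ has an integral exponent along it. The kernel of $\check K\to\check G$ acts on $X$ as it does on $\check\tau$. So by (D1), every non-integral simple real root is a descent.

If $\al$ is an integral descent, then $X$ is a pullback under $\pi_s$. It is then a summand of $B_sX'$, for a simple $X'$ whose support has dimension one less. If $\al$ is a non-integral descent, then the intertwining functor lowers the dimension of the support by one. Indeed, on each line it takes the clean extension of a local system on $\mathbb A^1$ to a skyscraper.

Continuing in this way, we reach a simple object $Z$ without descents. It is clean by Lemma \ref{lem:clean}. We have $E_{x_C}(BZ)\neq0$ for some $B$ and $C$. This module is free, so Lemma \ref{lem:lines} shows that $E_x(Z)\neq0$ for some $x$, which we can choose with the same twist as $Z$. By cleanness, $Z=\IC(\cL_x)$. As $Z$ has no descents, $x=x_{C'}$ for some chamber $C'$.

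Thus $X\in\check\fB$ and $d_\fc(X)\leq\dim O-d_0$. Equality holds because a move raises the dimension of the support by at most one.
\end{proof}

\subsection{Proof of Theorem \ref{thm:first}}\label{subsec:end}

Part (1) is contained in Lemma \ref{lem:descent}. By Propositions \ref{prop:dual}, \ref{prop:HC model} and \ref{prop:sheaf model}, Theorem \ref{thm:third} gives an equivalence $\cC\cong\check\cC$ of $\cS$-module categories. So the endomorphism ring of the sum of the indecomposable projectives in $\fB$ is the completion of $\bE$. This proves (2).

For (3), let $T$ be the translation functor to $\la_0$, and let $\pi$ be the projection to the partial flag variety. The projectives at $\la_0$ are the summands of the $TX$ with $X\in\cC$. The simple objects defining $\bE_\Theta$ are the summands of the $\pi_*X$ with $X\in\check\cC$.

The comonads $T^*T$ and $\pi^*\pi_*$ are both given by the coalgebra $B_\Theta=R\otimes_{R^{W_\Theta}}R$. There is no ambiguity in the comultiplication: it is a descent $2$-cocycle for a finite flat extension of a strictly henselian ring, so it is unique up to isomorphism. On both sides, the morphisms are therefore the spaces $\Hom(B_\Theta X,X')$, with the same composition. So (3) follows from (2). \qed

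\section{Proof of Theorem \ref{thm:second}}\label{sec:proof second}

In this section, we characterize standard modules and stalks in terms of the function $d_\fc$. The main work, in \S\ref{subsec:lengths}, is to compute this function for Harish-Chandra modules.

\subsection{Lengths}\label{subsec:lengths}

Keep the notation of \S\ref{subsec:standard}. Let $P_\ga$ be the projective cover of $L_\ga$, and put $d_\fc(\ga)=d_\fc(P_\ga)$.

The orbit $Q_\ga^\Psi$ defines an involution $\theta_\ga$ of $V$, which determines the dimension of the orbit. By \eqref{eq:genuine}, $\theta_\ga$ preserves $\Phi'$. By (M), its imaginary roots lie in $\Phi'$. Define
\[
\ell^\Psi(\ga)=\tfrac12\#\{\al\in\fc\mid\theta_\ga\al\in\fc\}+\tfrac12\dim V^{\theta_\ga}-\ell_0,
\]
where the constant $\ell_0$ is chosen so that $\ell^\Psi$ vanishes on the open orbit.

Let $\al$ be a simple root of $\Psi$, with reflection $s$. Call $\al$ an \emph{ascent} for $\ga$ if it is non-compact imaginary, or complex with $\theta_\ga\al\in\Psi$. Every orbit other than the open one has an ascent. The usual computation on lines of type $\al$ gives the following; see \cite[Chapter 8]{Vo} and \cite{RT05}.
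\begin{enumerate}
\item[(i)] If $\al\notin\Phi'$, then $[M_\ga^\Psi]=[M_\de^{s\Psi}]$ for a parameter $\de$ with the same involution and the same length.
\item[(ii)] If $\al\in\Phi'$, consider the expansion of $[B_sM_\ga^\Psi]$ in the $[M_\de^\Psi]$ when $\al$ is integral, and the expansion of $[M_\ga^\Psi]$ in the $[M_\de^{s\Psi}]$ when it is not. Every term has length at least $\ell^\Psi(\ga)-1$. Equality can hold only if $\al$ is an ascent for $\ga$, and then $\theta_\ga$ is determined by $\theta_\de$ and $\al$.
\item[(iii)] Suppose that $\al$ is an ascent for $\ga$. Then there is a parameter $\ga^+$ on an orbit of dimension one more, with the following properties. If $\al$ is integral, $L_{\ga^+}$ occurs in $B_sL_\ga$. If not, $\ga^+$ is the parameter of $L_\ga$ with respect to $s\Psi$. Its length is $\ell^\Psi(\ga)-1$ if $\al\in\Phi'$, and $\ell^\Psi(\ga)$ otherwise.
\end{enumerate}

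\begin{lem}\label{lem:triangular}
We have $d_\fc(\ga)=\ell^\Psi(\ga)$. Every composition factor $L_\ep$ of the radical of $M_\ga^\Psi$ satisfies $d_\fc(\ep)>d_\fc(\ga)$.
\end{lem}
\begin{proof}
The standard modules on the open orbit are the principal series with integrally dominant parameter \cite{HMSW}. By the proof of Proposition \ref{prop:HC model}, those in $\fB$ are exactly the $P_C/\fm P_C$, for suitable $\Psi$ with $\Psi\cap\Phi'=\fc(x_C)$. For such $\Psi$, the top of $P_C$ has full support. So it occurs in no other standard module.

Induction on the number of moves, using (i) and (ii), now shows that
\begin{equation}\label{eq:bound}
[M_\ga^\Psi:L_\ep]\neq0\quad\Longrightarrow\quad d_\fc(\ep)\geq\ell^\Psi(\ga).
\end{equation}
In particular, $d_\fc(\ga)\geq\ell^\Psi(\ga)$. The reverse inequality follows from (iii), by induction on the codimension of the orbit. Here we use that $P_\ga$ is a summand of $B_sP_{\ga^+}$ when $L_{\ga^+}$ occurs in $B_sL_\ga$.

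Suppose that $L_\ep$ occurs in $M_\ga^\Psi$ and that $\ell^\Psi(\ep)=\ell^\Psi(\ga)$. We show that $\theta_\ep=\theta_\ga$, by induction on the codimension of $Q_\ep^\Psi$. This is clear if that orbit is open. Otherwise, choose an ascent for $\ep$. Then $L_{\ep^+}$ occurs in some term $M_\de$ of the expansion in (i) or (ii). By \eqref{eq:bound} and (i)--(iii), $\de$ and $\ep^+$ have the same length. So $\theta_\de=\theta_{\ep^+}$ by induction, and hence $\theta_\ga=\theta_\ep$.

Thus $Q_\ep^\Psi$ and $Q_\ga^\Psi$ have the same dimension. But the radical of $M_\ga^\Psi$ is supported on the boundary of $Q_\ga^\Psi$, so $L_\ep$ does not occur in it.
\end{proof}

\subsection{Proof of Theorem \ref{thm:second}}

Let $N_\ga$ be the largest quotient of $P_\ga$ whose radical has only composition factors $L_\ep$ with $d_\fc(\ep)>d_\fc(\ga)$. This definition makes sense in any model, and is preserved by the equivalence $\cC\cong\check\cC$.

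On the side of representations, $M_\ga^\Psi$ is a quotient of $N_\ga$ by Lemma \ref{lem:triangular}. To prove that they are equal, we must show that $\Ext^1(M_\ga^\Psi,L_\ep)=0$ when $d_\fc(\ep)>d_\fc(\ga)$. Embed $L_\ep$ in the corresponding $*$-extension $\nabla_\ep$, which has the same composition factors as $M_\ep^\Psi$. We have $\Ext^1(M_\ga^\Psi,\nabla_\ep)=0$ by adjunction. We have $\Hom(M_\ga^\Psi,\nabla_\ep/L_\ep)=0$ by Lemma \ref{lem:triangular}. So the group vanishes, and $N_\ga=M_\ga^\Psi$.

On the side of sheaves, $d_\fc$ is the dimension of the support up to a constant, by Lemma \ref{lem:descent}. So Lemma \ref{lem:pure} identifies $N_\ga$ with the functor $X\mapsto\Hom(\cH^\bullet(X)|_{O_\ga},\cL_\ga)$. This proves the first assertion.

For the parity statement, normalize the kernels of $B_s$ and of the intertwining functors, and the local systems $\cL_x$, to lie in cohomological degree $0$. Then all the maps in Lemma \ref{lem:lines} have even degree. Let $X$ be obtained by applying these functors to some $j_!\cL_{x_C}$. The free module $E_x(X)$ is generically even, and hence even. By adjunction, there are no morphisms of odd degree between two such objects.

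The proof of Lemma \ref{lem:descent} exhibits each $\IC_\de[-\dim O_\de]$ as a summand of such an object. Its stalks are therefore even, by Lemma \ref{lem:pure}. \qed

\end{document}
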